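\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\nd}{\mathrm{nd}}
\newcommand{\tG}{\widetilde{\Gamma}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
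\newtheorem{example}[equation]{Example}

\begin{document}

\title{Regularizing birational maps that preserve an abelian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a group of birational maps preserving a fibration in abelian varieties acts by automorphisms on some projective model. This happens if and only if the same holds on the base and the stabilizer of every real valuation of the base acts through a finite group on the skeleton of the corresponding fiber. The base may have any dimension and any characteristic, and the action on it is arbitrary. We also describe all regularizable actions up to base change and isogeny. This extends a theorem of Favre and Kuznetsova on fiberwise maps of families over the disk.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf The regularization problem}.
A group of birational self-maps is \emph{regularizable} if it acts by automorphisms on some projective birational model. For a single map of a surface, this property is largely governed by degree growth \cite{DF01,BC16}. Few criteria are available in higher dimension; see \cite{Kuz26} for recent examples and a comparison with weaker notions.

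Favre and Kuznetsova \cite{FK} considered a family of polarized abelian varieties over the complex disk, with a bimeromorphic map $f$ preserving each fiber. Their main theorem \cite[Theorem~1]{FK} says that $f$ is regularizable if the family does not degenerate, and that the converse holds if $f$ has no root of unity among its eigenvalues on the first cohomology of a fiber. They also proved that families of translations are regularizable \cite[Theorem~5]{FK}, and conjectured a criterion for maps fixing the zero section.

They proposed three ways of extending their main theorem: allowing an action of infinite order on the base, allowing a base of higher dimension, and working over other discrete valuation rings. We give a necessary and sufficient condition which treats the three situations together. It holds over any excellent domain, applies to arbitrary groups, and involves no assumption on eigenvalues.

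\medskip
\noindent{\bf A criterion for abelian fibrations}.
Fix an excellent domain $R$ with fraction field $k$. For instance, $R$ may be any field, $\ZZ$, a complete discrete valuation ring, or the ring $\CC\{t_1,\dots,t_n\}$ of convergent power series. A \emph{function field} is a finitely generated extension $L$ of $k$. A \emph{model} of $L$ is an integral projective $R$-scheme with function field $L$. An action on $L$ by $R$-automorphisms is \emph{regularizable} if it is induced by an action on a model. By a \emph{valuation} we always mean a real-valued valuation which is non-negative on $R$.

Let $K$ be a function field, $P$ a torsor under an abelian variety $A$ over $K$, and $\Gamma$ a group of automorphisms of the $R$-scheme $P$. Then $\Gamma$ acts on $K=H^0(P,\cO_P)$. We say that $\Gamma$ is regularizable if its action on $K(P)$ is, and \emph{regularizable on the base} if its action on $K$ is. If $P$ is the generic fiber of a fibration $X\to B$, the automorphisms of the scheme $P$ are exactly the birational self-maps of $X$ that descend to birational self-maps of $B$. For $R=\CC\{t\}$ and $K=k$ we are in the setting of \cite{FK}; see \cite[\S4.1]{FK} for the passage between families and $R$-schemes.

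Each valuation $v$ of the algebraic closure $\bar K$ determines a real torus $\Sigma_v(A)$, the \emph{skeleton}, and a homomorphism $\tau_v\colon A(\bar K)\to\Sigma_v(A)$. It also determines a $\Sigma_v(A)$-torsor $\Sigma_v(P)$; see \S\ref{ss:skeleton}. For a Tate curve with parameter $q$, the skeleton is $\RR/v(q)\ZZ$. Let $\tG$ be the group of all lifts of elements of $\Gamma$ to $P_{\bar K}$, an extension of $\Gamma$ by $\Aut(\bar K/K)$. The stabilizer $\tG_v$ of $v$ acts on $\Sigma_v(P)$ by affine maps.

We use two operations, neither of which affects regularizability. A \emph{base change} replaces $K$ by a finite extension $K'$, and $\Gamma$ by the group induced on $P_{K'}$ by a finite index subgroup of $\tG$ preserving $K'$. This includes passing to a finite index subgroup of $\Gamma$. An \emph{isogeny} replaces $P$ by its quotient by a finite subgroup scheme of $A$, provided that the action descends.

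\begin{Theorem}\label{thm:main}
For any $K$, $P$ and $\Gamma$ as above, the following are equivalent.
\begin{enumerate}
\item The group $\Gamma$ is regularizable.
\item The group $\Gamma$ is regularizable on the base, and for every valuation $v$ of $\bar K$ the stabilizer $\tG_v$ acts on $\Sigma_v(P)$ through a finite group.
\item The group $\Gamma$ is regularizable on the base, and the following holds after a base change and an isogeny. There are a function field $F\subset K$ fixed pointwise by $\Gamma$, a model $S$ of $F$, an abelian scheme $H\to S$ and a semi-abelian scheme $G\to S$, such that $P=\Spec K\times_SH\times_SG$ and every $\gamma\in\Gamma$ acts by
\[
\gamma(b,x,y)=\bigl(\gamma b,\ h_\gamma x+a_\gamma(b),\ y+c_\gamma\bigr),
\]
where $h_\gamma$ is a group automorphism of $H_F$, $a_\gamma\in H(K)$ and $c_\gamma\in G(S)$.
\end{enumerate}
When these conditions hold, $\Gamma$ acts on models $Y$ of $K(P)$ and $B$ of $K$ related by a morphism $Y\to B$ whose generic fiber is $P$.
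\end{Theorem}

Condition (2) requires no uniformity in $v$. Condition (3) says that a regularizable action cannot couple the dynamics on the base with the degenerating part of the fiber. The last assertion shows that nothing is lost by forbidding modifications of the general fiber, as is done in \cite{FK}.

\begin{Corollary}\label{cor:groups}
Suppose that $\Gamma$ is regularizable on the base. Then $\Gamma$ is regularizable in each of the following cases:
\begin{enumerate}
\item every element of $\Gamma$ is regularizable;
\item $R$ is a field, and every $\Gamma$-invariant element of $K$ is algebraic over $R$.
\end{enumerate}
\end{Corollary}

Call $A$ \emph{non-degenerating} if $\Sigma_v(A)=0$ for all $v$, that is, if $A$ has potentially good reduction everywhere. Let $A^{\nd}$ be the largest non-degenerating abelian subvariety of $A_{\bar K}$.

\begin{Corollary}\label{cor:fiberwise}
A $K$-automorphism $f$ of $P$ is regularizable if and only if some iterate of $f$ acts on $P_{\bar K}/A^{\nd}$ as the translation by a point $s$ satisfying $\tau_v(s)=0$ for all $v$. In particular, if no eigenvalue of $f$ on $H^1_{\text{\rm\'et}}(P_{\bar K},\mathbb Q_\ell)$, $\ell\ne\operatorname{char}K$, is a root of unity, then $f$ is regularizable if and only if $A$ is non-degenerating.
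\end{Corollary}

Over the disk, the second assertion is the criterion of \cite[Theorem~1]{FK}. In that case there is one non-trivial valuation up to scaling, and $\tau_v(s)$ is always torsion. The first assertion then becomes \cite[Conjecture~4]{FK}, with the splitting understood up to isogeny.

Here is an outline of the proof of Theorem~\ref{thm:main}. The moduli point of $A$ has a finite orbit, so $A$ descends to a field $F$ on which a finite index subgroup acts trivially. The main step, Proposition~\ref{prop:rigid}, concerns an arbitrary regularizable action over $F$. It shows that a finite index subgroup changes any rational map to the degenerating part of $A$ only by adding elements of $G(S)$. Applied to the total space, this gives $(1)\Rightarrow(3)$. Applied to the base, it turns the translation part of $\Gamma$ into a homomorphism. For $(2)\Rightarrow(3)$ we must then find enough valuations that are periodic under the action on the base. We construct segments of such valuations and use a connectedness argument (Proposition~\ref{prop:periodic}).

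\medskip
\noindent{\bf Elliptic fibrations and translations}.
For fibers of dimension one, the criterion says that all examples come from isotrivial families or from elliptic surfaces.

\begin{Corollary}\label{cor:elliptic}
Let $R=k$ be an algebraically closed field and $A$ an elliptic curve with invariant $j\in K$. If $j\in k$, then $\Gamma$ is regularizable if and only if it is so on the base. If $j\notin k$, then $\Gamma$ is regularizable if and only if it is so on the base and, after a base change and an isogeny, it acts on $\Spec K\times_FE$ by
\[
\gamma(b,y)=(\gamma b,\ y+c_\gamma),\qquad c_\gamma\in E(F),
\]
where $E$ is an elliptic curve over a finite extension $F$ of $k(j)$ fixed pointwise by $\Gamma$.

In particular, for $j\notin k$, the translation by $s\in A(K)$ is regularizable if and only if the pair $(A_{\bar K},s)$ can be defined over the algebraic closure of $k(j)$.
\end{Corollary}

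Thus non-regularizable translations exist over surfaces, as Favre and Kuznetsova suspected. Example~\ref{ex:cremona} gives one in the Cremona group of $\PP^3$. They also asked whether regularizability along all analytic disks implies regularizability over a polydisk. Example~\ref{ex:tate} shows that it does not.

Over $\CC$ the obstruction for translations is topological. Let $S$ be a smooth complex projective variety, and $G\to S$ a semi-abelian scheme which is abelian over a dense open subset $\iota\colon U\hookrightarrow S$. Let $\mathbb H$ be the local system on $U$ with fibers $H_1(G_x,\ZZ)$. The exponential sequence attaches to each $s\in G(U)$ a class in $H^1(U,\mathbb H)$. Following \cite{GG07}, say that $s$ has \emph{no singularity} if the image of this class in every stalk of $R^1\iota_*\mathbb H$ is torsion.

\begin{Corollary}\label{cor:normal}
The following are equivalent: the translation by $s$ is regularizable; a positive multiple of $s$ extends to a section of $G$ over $S$; the section $s$ has no singularity.
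\end{Corollary}

\medskip
\noindent{\bf Further remarks}.
All our models are projective, and we do not consider other compactifications. The condition on the base cannot be made more explicit in this generality, since any birational map occurs as the base of a product.

The idea of locating the obstruction in the torus of the N\'eron model comes from \cite{FK}, as does the use of Mumford's degenerations to regularize translations. We replace the computations of dynamical degrees in \cite{FK} by arguments with valuations. Sections with no multiple extending to a semi-abelian model, even after an alteration, were found by Holmes \cite[\S7]{Hol19}. The link between the last two conditions of Corollary~\ref{cor:normal} is familiar in the theory of normal functions \cite{BPS08}; what we add is their link with regularization.

\medskip
\noindent{\bf Plan of the paper}.
Section~\ref{sec:fields} contains general facts on regularizable actions. Section~\ref{sec:skeleta} recalls skeleta and constructs the semi-abelian models that we need. The two main propositions are proved in \S\ref{sec:maps}, and Theorem~\ref{thm:main} in \S\ref{sec:proof}. The corollaries and examples occupy \S\ref{sec:appl}.

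\section{Regularizable actions on function fields}\label{sec:fields}

The \emph{join} of finitely many models is the closure of the generic point in their product over $R$. Joins, normalizations and blow-ups of invariant ideals take equivariant models to equivariant models. A valuation $v$, with valuation ring $\cO_v$, has a center on every model, and it extends to every larger field. Every non-generic point of an integral noetherian scheme is the center of a discrete valuation of its function field. If $\gamma$ is an automorphism of $\Spec L$ and $s$ is an $L$-point of a scheme, we write $\gamma^*s=s\circ\gamma$.

\subsection{Subfields and finite extensions}

For cyclic groups, part (a) below is in \cite[\S2.3]{FK}. The case of (c) concerning a product with an identity map is in \cite[\S2]{Kuz26}, where it is attributed to Bedford and Kim.

\begin{lemma}\label{lem:transfer}
Let a group $\Gamma$ act on a function field $M$.
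\begin{enumerate}
\item[(a)] If the action of a finite index subgroup is regularizable, so is that of $\Gamma$.
\item[(b)] If $M$ is finite over the compositum of finitely many invariant function fields on which the action is regularizable, then it is regularizable on $M$.
\item[(c)] If the action is regularizable on $M$, then it is so on every invariant function field $L\subset M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), a model on which the subgroup acts has finitely many translates under $\Gamma$, and we take their join. For (b), take the closure of the image of $\Spec M$ in a product of equivariant models, and normalize it in $M$.

For (c), let $Y$ be an equivariant model of $M$. Let $Z\subset Y\times_R\Spec L$ be the reduced closure of the image of $\Spec M$. It is integral, with function field $M$, and defines an equivariant morphism $\Spec L\to\Hilb(Y/R)$. The closure of the image is an invariant integral projective $R$-scheme. We show that its function field $L_0\subset L$ equals $L$.

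We have $Z=Z_0\otimes_{L_0}L$ for an integral subscheme $Z_0\subset Y\times_R\Spec L_0$. The dominant maps $Z\to Z_0\to Y$ show that $Z_0$ also has function field $M$. The generic fiber $\Spec(M\otimes_{L_0}L)$ of $Z\to Z_0$ is integral with function field $M$. So the multiplication $M\otimes_{L_0}L\to M$ is injective, and $L=L_0$.
\end{proof}

\subsection{Monomial actions}

Special cases of the next lemma follow from degree growth or from the absence of algebraically stable models; see \cite{DF01,LU21,Kuz26}.

\begin{lemma}\label{lem:monomial}
Let $T$ be a torus over a field $\kappa$. A group $\Gamma$ of group automorphisms of $T$ which is regularizable over $\kappa$ is finite.
\end{lemma}

\begin{proof}
We may assume that $\kappa$ is algebraically closed and that $\Gamma$ acts on a normal projective model $Y$ of $\kappa(T)$. Let $\mathsf M$ and $\mathsf N$ be the character and cocharacter lattices. For $n\in\mathsf N$, let $w_n$ be the valuation $w_n(\sum c_mz^m)=\min\{\langle m,n\rangle: c_m\neq0\}$.

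Let $D$ be a Cartier divisor on $Y$. For a valuation $w$, let $w(D)$ be the value of $w$ on a local equation of $D$ at its center. The finite sum $\sum_E\ord_E(D)E$ over the prime divisors of $T$ is the divisor on $T$ of a rational function $h$, unique up to a scalar multiple of a character. Put
\[
\varphi_D(n)=w_n(D)-w_n(h).
\]
This defines a homomorphism $\Pic(Y)\to\ZZ^{\mathsf N}/\mathsf M$ to the integer-valued functions on $\mathsf N$ modulo linear ones. The target embeds in a product of copies of $\ZZ$ by $\varphi\mapsto(\varphi(n+n')-\varphi(n)-\varphi(n'))_{n,n'}$. Since $Y$ is normal, $\Pic^0(Y)$ is divisible, so it maps to zero. By the theorem of the base, the image is generated by $\varphi_{D_1},\dots,\varphi_{D_\rho}$ for some very ample divisors $D_i$.

Suppose that $D$ is very ample, and let $f_0,\dots,f_l\in\kappa(T)$ be a basis of $H^0(Y,\cO(D))$. Then $w(D)=-\min_iw(f_i)$ for all $w$. So the $hf_i$ are Laurent polynomials, and
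\[
\varphi_D(n)=-\min_{m\in\Delta_D}\langle m,n\rangle,
\]
where $\Delta_D$ is the convex hull of their exponents. This polytope has non-empty interior, because the $f_i/f_0$ generate $\kappa(T)$. The walls along which $\varphi_D$ fails to be linear are normal to the edges of $\Delta_D$, and each edge gives such a wall. Hence every edge of $\Delta_D$ is parallel to an edge of one of the $\Delta_{D_i}$.

Apply this to $\gamma^*D$, whose polytope is a translate of $\gamma^*\Delta_D$. We find that the primitive edge vectors of $\Delta_D$ have finite $\Gamma$-orbits. They span $\mathsf M_\RR$, so $\Gamma$ is finite.
\end{proof}

\section{Skeleta and semi-abelian models}\label{sec:skeleta}

\subsection{The skeleton}\label{ss:skeleton}
Let $A$ be an abelian variety over a function field $L$, let $v$ be a valuation of $\bar L$, and let $\KK$ be the completion of $\bar L$. Then $A_\KK$ extends uniquely to a semi-abelian scheme $G$ over $\cO_\KK$. Let $\mathsf N$ be the cocharacter lattice of the maximal torus of the special fiber. Raynaud's uniformization gives a lattice $\Lambda\subset\mathsf N_\RR$ and a homomorphism
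\[
\tau_v\colon A(\KK)\longrightarrow\Sigma_v(A):=\mathsf N_\RR/\Lambda .
\]
For the trivial valuation $\Sigma_v(A)=0$. We use the following standard properties; see \cite[\S1]{BL91}, \cite[\S6.5]{Ber90} and \cite[\S4]{Gub10}.
\begin{enumerate}
\item[(S1)] The kernel of $\tau_v$ is $G(\cO_\KK)$, and the torsion points of $A$ have dense image.
\item[(S2)] $\Sigma_v$ is an additive functor and $\tau_v$ is natural. So isogenies induce finite coverings. By Poincar\'e reducibility, embeddings induce maps with finite kernel, and surjections induce surjections.
\item[(S3)] $\Sigma_v$ and $\tau_v$ are compatible with extensions of valued fields. In particular, the value of $\tau_v$ at a point over a valued extension of $\KK$ depends only on the associated point of the Berkovich space of $A_\KK$.
\end{enumerate}
For an $A$-torsor $P$, set $\Sigma_v(P)=P(\KK)\times^{A(\KK)}\Sigma_v(A)$. Any automorphism of the scheme $P_{\bar L}$ which preserves $v$ acts on it by transport of structure.

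If $v$ is a valuation of $L$ only, we define $\Sigma_v$ and $\tau_v$ using any extension to $\bar L$; all extensions are conjugate. If $v$ is discrete and $A$ has semi-abelian reduction at $v$, then $\tau_v(A(L))$ is finite, as it embeds in the component group of the N\'eron model \cite[\S7.4]{BLR90}.

\subsection{Good models}
Let $A$ be an abelian variety over a function field $F$. A \emph{good model} of $A$ is a semi-abelian scheme $G$ with generic fiber $A$, over a normal model $S$ of $F$, such that:
\begin{enumerate}
\item[(G1)] $G$ is open and dense in an integral projective $S$-scheme $\bar G$ to which all translations by $G(S)$ extend;
\item[(G2)] $G(S)=\{s\in A(F):\tau_v(s)=0\text{ for all valuations }v\text{ of }F\}$;
\item[(G3)] the torsion subgroup of $A(F)/G(S)$ is finite.
\end{enumerate}
We construct good models from three known results.

\smallskip
\noindent\emph{Alexeev's compactification} (\cite[\S1.1, \S5.10]{Ale02}, \cite[Chapter~3]{Ols08}). The moduli stack of principally polarized abelian varieties of dimension $g$ is contained in a proper Artin stack over $\ZZ$ with finite diagonal. An object of this stack over $S$ includes a semi-abelian scheme $G$ acting on a flat projective scheme $Q$, both of relative dimension $g$. The geometric fibers of $Q$ are reduced and have finitely many orbits, with connected reduced stabilizers. By \cite[Theorem~2.7]{EHKV01}, the stack has a finite surjective cover by a scheme.

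\smallskip
\noindent\emph{Extension of sections} \cite[Proposition~6.2]{GLL15}. Over a regular integral noetherian scheme, any rational section of a proper morphism whose geometric fibers contain no rational curve extends to a section.

\smallskip
\noindent\emph{Gabber's local uniformization} \cite[Exp.~VII, Th.~1.1 and Exp.~II, Th.~3.2.1]{ILO14}. An integral excellent scheme $S$ has an alteration $S'\to S$ with a finite open cover $(S'_i)$ such that each $S'_i\to S$ factors through a regular integral scheme which is dominant and generically finite over $S$.

\begin{proposition}\label{prop:good}
Finitely many principally polarized abelian varieties over $F$ admit good models over a common $S$, after a finite extension of $F$.
\end{proposition}

\begin{proof}
The output of Step 1 persists under alterations of $S$, and the modification in Step 2 depends only on $S$. So it suffices to treat one abelian variety $A$.

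\emph{Step 1: (G1).} After a finite extension, the moduli point of $A$ lifts to a proper scheme covering Alexeev's stack. By Chow's lemma, we obtain $G$ and $Q$ over a normal model $S$, with $G_F=A$.

Each geometric fiber of $Q$ has an orbit of dimension $g$. Such an orbit is open and has trivial stabilizer, and $Q\to S$ is smooth along it. So, \'etale locally at each point of $S$, there is a section $\sigma$ of $Q$ through such an orbit. Nearby, the stabilizer of $\sigma$ is finite by semicontinuity, hence trivial. The orbit map $G\to Q$ of $\sigma$ is then an open immersion on fibers, and therefore an open immersion.

Finitely many such \'etale neighborhoods cover $S$. Normalize $S$ in a finite Galois extension containing their function fields. We then have an open cover $S_1,\dots,S_r$ of $S$, with such a section $\sigma_i$ over each $S_i$. After a modification of $S$, every $\sigma_i$ extends to a section of $Q$ over $S$. The map
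\[
G\to Q\times_S\dots\times_SQ,\qquad a\mapsto(a\sigma_1,\dots,a\sigma_r),
\]
is an immersion over each $S_i$, and it is equivariant for the diagonal action. Let $\bar G$ be the closure of its image.

\emph{Step 2: (G2).} One inclusion follows from (S1). Conversely, let $\tau_v(s)=0$ for all $v$. Every point of the closure $\bar s$ of $s$ in $\bar G$ is the center of a valuation, so $\bar s\subset G$. The fibers of $\bar s\to S$ are proper subschemes of semi-abelian varieties, and contain no rational curve. Let $S'\to S$ be Gabber's alteration. By the extension theorem, $s$ extends over each $S'_i$, so $s\in G(S')$.

By Raynaud--Gruson flattening, we may replace $S$ by a normalized blow-up and $S'$ by its strict transform so that $S'\to S$ is finite. This does not depend on $s$. Now the closure of $s$ in $G$ is the image of $S'$. It is finite and birational over the normal scheme $S$, hence is a section.

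\emph{Step 3: (G3).} Partition $S$ into finitely many integral locally closed subschemes $Z$ on which the toric rank is constant. Then $G_Z$ is an extension of an abelian scheme by a torus \cite[I.2.11]{FC90}, so multiplication by any $n\ge1$ is finite on $G_Z$. Choose a discrete or trivial valuation $v_Z$ centered at the generic point of $Z$. Each group $\tau_{v_Z}(A(F))$ is finite. It therefore suffices to show that $s\in G(S)$ whenever $ns\in G(S)$ and $\tau_{v_Z}(s)=0$ for all $Z$.

The closure of such an $s$ in $G$ lies in $[n]^{-1}(ns)$. It is thus quasi-finite, separated and birational over $S$, and is an open subset of $S$ by Zariski's main theorem. Over each $Z$ it is finite and its image contains the generic point. So it is all of $S$.
\end{proof}

\subsection{Non-degenerating factors}\label{ss:factors}
Call $A$ \emph{purely degenerating} if $A^{\nd}=0$. By (S2), $A$ is non-degenerating if all its geometric simple factors are, and purely degenerating if none of them is. So every abelian variety is geometrically isogenous to a product of one variety of each kind, and there is no non-zero homomorphism between the two kinds, in either direction. By (S3), both notions are unchanged under extension of function fields.

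If $A$ is non-degenerating, a good model $G$ has toric rank zero at every point of $S$. It is then an abelian scheme, and $G=\bar G$.

\begin{lemma}\label{lem:detect}
Let $A$ be purely degenerating over $F$. There are finitely many discrete valuations $v_i$ of $F$ such that $\End(A)$ acts faithfully on $\prod_i\Sigma_{v_i}(A)$.
\end{lemma}

\begin{proof}
Each geometric simple factor is isogenous to a principally polarized one, which has a good model over a finite extension of $F$. Some fiber of this model has positive toric rank. Choose a discrete valuation centered at the corresponding point, and restrict it to $F$. We obtain valuations $v_i$ such that every non-zero abelian subvariety $C\subset A$ has $\Sigma_{v_i}(C)\ne0$ for some $i$. If an endomorphism $u$ vanishes on all the $\Sigma_{v_i}(A)$, then $\Sigma_{v_i}(u(A))=0$ for all $i$ by (S2). Hence $u=0$.
\end{proof}

\section{Maps to a degenerating abelian variety}\label{sec:maps}

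\subsection{Group automorphisms}

\begin{lemma}\label{lem:linear}
Let $C$ be a purely degenerating abelian variety over a function field $F$, with semi-abelian reduction at all discrete valuations. Any regularizable group $\Gamma$ of group automorphisms of $C$ over $F$ is finite.
\end{lemma}

\begin{proof}
Let $v$ be a discrete valuation of $F$, with residue field $\kappa$. The group acts on the N\'eron model of $C$ over $\cO_v$, and preserves the maximal torus $T$ of its special fiber. By Lemma~\ref{lem:detect}, it suffices to show that $\Gamma$ acts on $T$ through a finite group.

The N\'eron model is regular. The order of vanishing at the generic point of $T$ is thus a $\Gamma$-invariant discrete valuation $w$ of $F(C)$. Its residue field contains $\kappa(T)$, equivariantly. Choose $h_1,\dots,h_r\in\cO_w^\times$ lifting generators of $\kappa(T)$ over $\kappa$.

Base changing an equivariant model of $F(C)$ to $\cO_v$ and taking the closure of the generic point, we obtain an equivariant integral projective $\cO_v$-scheme $Y$ with function field $F(C)$. Let $y$ be the center of $w$ on $Y$, and write $h_i=a_i/a_0$ with $a_0,\dots,a_r\in\cO_{Y,y}$. Consider the coherent ideal sheaf defined by the condition $w\geq w(a_0)$. It is $\Gamma$-invariant, so $\Gamma$ acts on its blow-up $Y'$. The center $y'$ of $w$ on $Y'$ lies in the chart where $a_0$ generates the ideal. Hence $h_i\in\cO_{Y',y'}$ for all $i$.

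The closure of $y'$ is therefore an invariant projective $\kappa$-variety whose function field contains $\kappa(T)$. By Lemma~\ref{lem:transfer}(c), applied over $\kappa$, the action on $\kappa(T)$ is regularizable. We conclude by Lemma~\ref{lem:monomial}.
\end{proof}

\subsection{A rigidity statement}
For the rest of this section, $A$ is a purely degenerating abelian variety over $F$ with a good model $G\to S$. We also fix a function field $M$ which is a regular extension of $F$, and a group $\Gamma$ acting on $M$ over $F$ \emph{in a regularizable way}. No assumption is made on the geometry of $M$.

We shall use the following standard fact. If $V$ is a geometrically integral closed subvariety of an abelian variety, then for large $N$ the image of
\begin{equation}\label{eq:difference}
V^{2N}\ni(x_1,y_1,\dots,x_N,y_N)\longmapsto\sum_i(x_i-y_i)
\end{equation}
is an abelian subvariety independent of $N$. We denote it by $\langle V-V\rangle$.

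\begin{proposition}\label{prop:rigid}
There is a finite index subgroup $\Gamma'\subset\Gamma$ such that $\gamma^*s-s\in G(S)$ for all $\gamma\in\Gamma'$ and all $s\in A(M)$.
\end{proposition}

\begin{proof}
The group $A(M)/A(F)$ is finitely generated by the Lang--N\'eron theorem \cite[Theorem~2.1]{Con06}. It is torsion-free because $F$ is algebraically closed in $M$. Lift a basis to $\mathbf s=(s_1,\dots,s_n)\in A^n(M)$. It suffices to treat the $s_i$. We have
\[
\gamma^*\mathbf s=m_\gamma\mathbf s+p_\gamma,\qquad m_\gamma\in\GL_n(\ZZ),\quad p_\gamma\in A^n(F).
\]
This defines an affine action of $\Gamma$ on $A^n$. It preserves the closure $V$ of the image of $\mathbf s$, which is geometrically integral.

The map \eqref{eq:difference} onto $C=\langle V-V\rangle$ is equivariant, where $\gamma$ acts on $C$ by $m_\gamma$. By Lemma~\ref{lem:transfer}, the action is regularizable on $F(V)$, hence on $F(V^{2N})$, hence on $F(C)$. As a subvariety of $A^n$, the variety $C$ satisfies the hypotheses of Lemma~\ref{lem:linear}. After passing to a finite index subgroup, every $m_\gamma$ is thus the identity on $C$. Then $x\mapsto m_\gamma x+p_\gamma-x$ is constant on $V$. In other words
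\[
e_\gamma:=\gamma^*\mathbf s-\mathbf s\in A^n(F),
\]
and $\gamma\mapsto e_\gamma$ is a homomorphism.

Let $Y\subset\PP^l_R$ be an equivariant model of $M$. Let $Z\subset\PP^l_F$ be the closure of the image of $\Spec M$ in $Y\times_R\Spec F$. It is geometrically integral, say of dimension $q$ and degree $d$. We claim that
\begin{equation}\label{eq:bound}
\tau_v(d!\,e_\gamma)=0\quad\text{for all $\gamma\in\Gamma$ and all valuations $v$ of $\bar F$.}
\end{equation}
We may assume that $v$ is non-trivial. Let $\KK$ be the completion of $\bar F$, and let $\mathcal Z$ be the closure of $Z_\KK$ in $Y\times_R\Spec\cO_\KK$. It is flat over $\cO_\KK$, and $\Gamma$ acts on it. The residue field is infinite, so a general linear projection $\mathcal Z\to\PP^q_{\cO_\KK}$ is finite, of generic degree $d$.

Consider the valuations of $\KK(Z)$ which extend $v$ and are centered at a $q$-dimensional component of the special fiber of $\mathcal Z$. This set is $\Gamma$-invariant. It is also the set of extensions of the Gauss valuation of $\KK(\PP^q)$, so it has between $1$ and $d$ elements. Hence $\gamma^{d!}$ fixes one of them, say $w$. The points $\mathbf s$ and $(\gamma^{d!})^*\mathbf s=\mathbf s+d!\,e_\gamma$ over the valued field $(\KK(Z),w)$ then define the same Berkovich point of $A^n_\KK$. Now (S3) gives \eqref{eq:bound}.

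By (G2), we get $d!\,e_\gamma\in G(S)^n$. By (G3), the homomorphism $\gamma\mapsto e_\gamma\bmod G(S)^n$ has finite image, and we take its kernel.
\end{proof}

\subsection{Periodic valuations}
A valuation of $M$ is \emph{periodic} if its $\Gamma$-orbit is finite.

\begin{proposition}\label{prop:periodic}
Let $s\in A(M)$ satisfy $\gamma^*s-s\in G(S)$ for all $\gamma\in\Gamma$. If $\tau_v(s)$ is torsion for every periodic valuation $v$ of $M$, then a positive multiple of $s$ belongs to $G(S)$.
\end{proposition}

\begin{proof}
For $m\geq1$, let $V_m\subset\bar G$ be the closure of the image of $ms$. Let $S_m\subset S$ be the complement of the image of $V_m\setminus G$; it is open. By (S1), a point $x$ lies in $S_m$ if and only if $\tau_v(ms)=0$ for all valuations $v$ of $M$ centered at $x$. In particular $S_m\subset S_{mm'}$. We first show that every $x\in S$ lies in some $S_m$. This is clear for the generic point. Fix another point $x$, and in Steps 1--3 pull everything back to $\Spec\cO_{S,x}$.

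\smallskip
\emph{Step 1: choice of a model.} Let $B$ be an equivariant model of $M$ dominating $S$. After a normalized blow-up of the fiber $B_x$, this fiber is the support of a Cartier divisor. The order along one of its components is a periodic valuation $v$ centered at $x$. Replacing $s$ by a multiple, we may assume that $\tau_v(s)=0$.

By (G1), $\Gamma$ acts on $V_1$ through the translations by $\gamma^*s-s$. Replacing $B$ by the closure of the graph of $s$, we may thus assume that $s$ is a morphism $B\to\bar G$. The open set $W=s^{-1}(G)$ is invariant. After another normalized blow-up, $B\setminus W$ is the support $D$ of an invariant Cartier divisor.

The fiber $B_x$ meets $W$, since both contain the center of $v$. It is connected by Zariski's connectedness theorem, because $S$ is normal and $F$ is algebraically closed in $M$. If $B_x\subset W$, then $x\in S_1$ and we are done. Otherwise some irreducible component $E$ of $B_x$ meets both $W$ and $D$. We show that this is impossible.

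\smallskip
\emph{Step 2: a segment of periodic valuations.} Let $y$ be a generic point of $E\cap D$. The ring $\cO_{B,y}$ is excellent, normal and of dimension two. By Lipman's theorem \cite{Lip78}, its spectrum is resolved by repeatedly blowing up the singular points and normalizing. Further blow-ups make the total transform of $E\cup D$ a divisor with simple normal crossings. If at each stage we blow up all the offending points, the process is equivariant under the stabilizer of $y$ and $E$, which has finite index in $\Gamma$.

Choose a point $y'$ over $y$ on the strict transform of $E$. There are regular parameters $z_1,z_2$ at $y'$ such that this strict transform is $\{z_1=0\}$ and the preimage of $D$ is $\{z_2=0\}$. For $t\in[0,1]$, let $v_t$ be the monomial valuation with $v_t(z_1)=1$ and $v_t(z_2)=t$. It depends only on $t$ and on the ideals $(z_1)$, $(z_2)$, so it is periodic. For every $h\in M^\times$, the function $t\mapsto v_t(h)$ is continuous.

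By hypothesis, the order $o(t)$ of $\tau_{v_t}(s)$ is finite for all $t$. The center of $v_0$ on $B$ is the generic point of $E$, which lies in $W$. For $t>0$ the center of $v_t$ is $y\in D$. Hence all the $v_t$ are centered over $x$, and
\begin{equation}\label{eq:jump}
o(0)=1,\qquad o(t)>1\quad\text{for }t>0.
\end{equation}

\smallskip
\emph{Step 3: the level sets of $o$ are closed.} Fix $m\ge1$. Choose a model $B'$ over $B$, not necessarily equivariant, on which $ls$ is a morphism to $\bar G$ for each divisor $l$ of $m$. Put $W_l=B'_x\cap(ls)^{-1}(G)$. This is open in $B'_x$, and $W_l\subset W_m$.

We claim that $W_l$ is also closed in $W_m$. Let $\eta\in W_l$ specialize to $\eta'\in W_m$, and realize this specialization by a valuation ring $\cO$ of $\kappa(\eta)$ containing $\kappa(x)$. Then $ms\in G_x(\cO)$. Multiplication by $m/l$ is finite on the semi-abelian variety $G_x$, so the point $ls\in G_x(\kappa(\eta))$ lies in $G_x(\cO)$. Since $\bar G$ is separated, $\eta'\in W_l$.

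Consequently, the complement in $W_m$ of the $W_l$ with $l\mid m$, $l<m$, has the form $\Omega\cap B'_x$ with $\Omega$ open in $B'$. We have $o(t)=m$ if and only if $v_t$ is centered in $\Omega$. Cover $\Omega$ by finitely many affine open sets. The condition becomes that $v_t$ is non-negative on the coordinate ring of one of them, and this is closed in $t$.

By a theorem of Sierpi\'nski \cite{Sie18}, a partition of $[0,1]$ into countably many closed sets has only one non-empty member. So $o$ is constant, contradicting \eqref{eq:jump}.

\smallskip
\emph{Step 4: conclusion.} We return to the original $s$ and $S$. The sets $S_m$ cover $S$, so $S=S_m$ for some $m$, by quasi-compactness. Then $V_m$ is proper over $S$ and contained in $G$. Let $V$ be its generic fiber, which is geometrically integral. For every valuation $v$ of $\bar F$, the map $\tau_v$ vanishes on $V(\bar F)$, and hence on the $\bar F$-points of $C=\langle V-V\rangle$. By (S1) and (S2), $C$ is non-degenerating, so $C=0$. Thus $ms\in A(F)$, and $ms\in G(S)$ by (G2).
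\end{proof}

\section{Groups preserving an abelian fibration}\label{sec:proof}

We return to a triple $(K,P,\Gamma)$ as in the introduction.

\subsection{Base change and isogeny}
Call an equivariant model $Y$ of $K(P)$ \emph{strict} if $P\dto Y$ is a morphism.

\begin{lemma}\label{lem:operations}
\begin{enumerate}
\item[(a)] Regularizability, regularizability on the base, and condition (2) of Theorem~\ref{thm:main} are unaffected by base changes and isogenies.
\item[(b)] If a strict model exists, there is an equivariant morphism of models $Y\to B$ with generic fiber $P$.
\item[(c)] If a strict model exists after a base change or an isogeny, then one exists before it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two properties are covered by Lemma~\ref{lem:transfer}. A base change replaces $\tG$ by a finite index subgroup. An isogeny induces an equivariant finite covering of skeleta. Neither changes the finiteness required in (2).

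(b) By Lemma~\ref{lem:transfer}(c), $K$ has an equivariant model $B$. Replace a strict model $Y$ by the normalized graph of $Y\dto B$. We get a birational morphism from $P$ to the normal projective generic fiber $Y_K$. An ample bundle on $Y_K$ pulls back to a nef and big bundle on $P$, which is ample because $P_{\bar K}$ is an abelian variety. So $P\to Y_K$ is finite, hence an isomorphism.

(c) For an isogeny $P\to P'$, normalize a strict model of $K(P')$ in $K(P)$. For a base change to $K'$, take $Y'\to B'$ with generic fiber $P_{K'}$, as in (b). The map $P_{K'}\to Y'\times_RP$ is a proper monomorphism, hence a closed immersion, and $P_{K'}$ is flat over $P$. This gives a morphism $P\to\Hilb(Y'/R)$. It extends the map used in Lemma~\ref{lem:transfer}(c) for the subfield $K(P)\subset K'(P)$. The model obtained there is thus strict for a finite index subgroup of $\Gamma$. The join of its translates is strict for $\Gamma$.
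\end{proof}

\subsection{A normal form}
The next statement holds whether or not $\Gamma$ is regularizable.

\begin{proposition}\label{prop:normal}
After a base change and an isogeny, there is a function field $F\subset K$ with the following properties.
\begin{enumerate}
\item[(a)] $\Gamma$ fixes $F$ pointwise and $K/F$ is regular. If $\dim A=1$, then $F$ is a finite extension of $k(j)$, where $j$ is the invariant of the original curve $A$.
\item[(b)] $P=\Spec K\times_FA_1\times_FA_2$, where $A_1$ is non-degenerating and $A_2$ is purely degenerating. They have good models $H$ and $G$ over the same model $S$ of $F$.
\item[(c)] Every $\gamma\in\Gamma$ acts by
\begin{equation}\label{eq:form}
\gamma(b,x,y)=\bigl(\gamma b,\ h_\gamma x+a_\gamma(b),\ u_\gamma y+s_\gamma(b)\bigr),
\end{equation}
where $h_\gamma$ and $u_\gamma$ are group automorphisms over $F$, $a_\gamma\in A_1(K)$ and $s_\gamma\in A_2(K)$.
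\end{enumerate}
\end{proposition}

\begin{proof}
A succession of base changes and isogenies amounts to one base change followed by one isogeny. The class of $P$ is killed by some $n\ge1$. The action descends to $P/A[n]$, which is a trivial torsor. So we may assume that $P=A$.

Choose a polarization of $A$, and a large integer $N$ prime to the characteristic. The field $K(A[N])$ is stable under $\tG$, so we may assume that $A$ has a level $N$ structure. We obtain a $K$-point $\mu$ of the fine moduli scheme \cite[Theorem~7.9]{MFK94}. For $\gamma\in\Gamma$, the point $\gamma^*\mu$ represents $A$ with another polarization of the same degree and another level structure. Up to automorphisms, $A$ has only finitely many polarizations of a given degree \cite[Theorem~18.1]{Mil86}. Hence $\mu$ has a finite orbit, and we may assume that it is fixed. Let $F\subset K$ be the field generated by $\mu$ over $k$. Then $\Gamma$ fixes $F$ pointwise, and $A=(A_0)_K$ for an abelian variety $A_0$ over $F$. In dimension one, $F$ is finite over $k(j)$.

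If $F'\subset\bar K$ is finite over $F$, its pointwise stabilizer has finite index in $\tG$ and preserves $KF'$. So we are free to replace $(F,K)$ by $(F',KF')$. In this way we make $K/F$ regular, a property that persists under further replacements. We also arrange that there is an isogeny $\phi\colon A_0\to A_1\times A_2$ as in \S\ref{ss:factors}, with $A_1$ and $A_2$ principally polarized. By Proposition~\ref{prop:good}, we may assume that they have good models over a common $S$.

Since $K/F$ is regular, all endomorphisms of $(A_0)_K$ are defined over $F$, by Chow's theorem \cite[Theorem~3.19]{Con06}. Taking linear parts thus gives a homomorphism $\Gamma\to\End(A_0)^\times$. Choose $n'$ with $\ker\phi\subset A_0[n']$. The elements whose linear part is $1$ modulo $n'\End(A_0)$ form a finite index subgroup, and their action descends through $\phi$. It has the form \eqref{eq:form}, since there are no non-zero homomorphisms between $A_1$ and $A_2$.
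\end{proof}

\begin{lemma}\label{lem:explicit}
Suppose that $P=\Spec K\times_SH\times_SG$, with $H$ abelian and $G$ semi-abelian over a model $S$ of a pointwise fixed field $F$, and that $\Gamma$ acts as in \eqref{eq:form}. Let $v$ be a valuation of $\bar K$, and $\Gamma_v\subset\Gamma$ the stabilizer of $v|_K$. Then $\tG_v$ acts on $\Sigma_v(P)$ through a finite group if and only if the set
\[
\bigl\{\bigl(\Sigma_v(u_\gamma),\tau_v(s_\gamma)\bigr):\gamma\in\Gamma_v\bigr\}
\]
is finite.
\end{lemma}

\begin{proof}
We have $\Sigma_v(P)=\Sigma_v(G_F)$. The group $\tG_v$ maps onto $\Gamma_v$, because the extensions of $v|_K$ are conjugate. A lift of $\gamma$ is the composition of a fiberwise affine map with the map induced by an automorphism $\sigma$ of $\bar K/F$ preserving $v$. The first acts on the skeleton by $z\mapsto\Sigma_v(u_\gamma)z+\tau_v(s_\gamma)$. The second acts linearly, through the Galois action on the cocharacters of the torus of $G_x$, where $x$ is the center of $v$ on $S$. This Galois action has finite image, and the lemma follows.
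\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:main}
The implication $(3)\Rightarrow(2)$ follows from Lemmas~\ref{lem:operations}(a) and~\ref{lem:explicit}, as $\tau_v$ vanishes on $G(S)$.

For the other implications, we may assume by Lemma~\ref{lem:operations} that $(K,P,\Gamma)$ is in the normal form of Proposition~\ref{prop:normal}. Consider the condition
\begin{equation}\label{eq:star}
u_\gamma=1\ \text{ and }\ s_\gamma\in G(S)\quad\text{for all $\gamma$ in a finite index subgroup of $\Gamma$.}
\end{equation}
Both (1) and (2) imply that $\Gamma$ is regularizable on the base; for (1), use Lemma~\ref{lem:transfer}(c). We assume this from now on. Then \eqref{eq:star} implies (3). So it remains to show that each of (1) and (2) implies \eqref{eq:star}, and that \eqref{eq:star} yields a strict model.

\medskip
\noindent\emph{Condition (1) implies \eqref{eq:star}.}
The field $M=K(P)$ is a regular extension of $F$. Apply Proposition~\ref{prop:rigid} to the point $\xi\in A_2(M)$ given by the projection $P\to A_2$. On a finite index subgroup, $\gamma^*\xi-\xi\in G(S)$. This is exactly \eqref{eq:star}.

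\medskip
\noindent\emph{Condition (2) implies \eqref{eq:star}.}
Every discrete valuation $v$ of $F$ has a periodic extension to $K$. Indeed, an equivariant model of $K$ gives an equivariant integral projective $\cO_v$-scheme with function field $K$. Its special fiber has finitely many generic points. Their local rings have dimension one, so by the Krull--Akizuki theorem they are dominated by a finite non-empty set of valuation rings of $K$. This set is invariant.

Apply this to the valuations given by Lemma~\ref{lem:detect} for $A_2$. By (2) and Lemma~\ref{lem:explicit}, the homomorphism $\gamma\mapsto u_\gamma$ has finite image. We may thus assume that $u_\gamma=1$ for all $\gamma$. Then
\[
s_{\gamma\delta}=\delta^*s_\gamma+s_\delta .
\]
By Proposition~\ref{prop:rigid} with $M=K$, we may also assume that $\delta^*s-s\in G(S)$ for all $\delta\in\Gamma$ and $s\in A_2(K)$. Hence
\begin{equation}\label{eq:hom}
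\Gamma\longrightarrow A_2(K)/G(S),\qquad\gamma\longmapsto s_\gamma,
\end{equation}
is a homomorphism.

Fix $\gamma$, and let $v$ be a periodic valuation of $K$. Some power $\gamma^m$ fixes $v$. By (2) and Lemma~\ref{lem:explicit}, the points $\tau_v(s_{\gamma^{mn}})=mn\,\tau_v(s_\gamma)$, $n\in\ZZ$, form a finite set. So $\tau_v(s_\gamma)$ is torsion. Proposition~\ref{prop:periodic} now shows that \eqref{eq:hom} takes torsion values. Since $F$ is algebraically closed in $K$, these values lie in the torsion subgroup of $A_2(F)/G(S)$, which is finite by (G3). This proves \eqref{eq:star}.

\medskip
\noindent\emph{Condition \eqref{eq:star} yields a strict model.}
By Lemma~\ref{lem:operations}(c), we may assume that \eqref{eq:star} holds on all of $\Gamma$. Let $B$ be an equivariant model of $K$ dominating $S$. The scheme $H$ is projective over $S$, and $A_1(F)=H(S)$ by (G2). By the Lang--N\'eron theorem, $A_1(K)$ is generated by $H(S)$ and finitely many points $a_1,\dots,a_n$. Let
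\[
B'\subset B\times_SH\times_S\dots\times_SH
\]
be the closure of the graph of $(a_1,\dots,a_n)$. Every element of $A_1(K)$ extends to a morphism $B'\to H$. This applies in particular to the $\gamma^*a_i$, so $\Gamma$ acts on $B'$. It also applies to the $a_\gamma$.

Each $h_\gamma$ extends to $H$ because $S$ is normal \cite[I.2.7]{FC90}. The translation by $s_\gamma$ extends to $\bar G$ by (G1). So \eqref{eq:form} defines an action on the closure of $P$ in $B'\times_SH\times_S\bar G$, and this closure is a strict model. Together with Lemma~\ref{lem:operations}, this proves (1) and the last assertion of the theorem.\qed

\section{Applications and examples}\label{sec:appl}

\subsection{Proof of Corollary~\ref{cor:groups}}
Put $\Gamma$ in normal form.

(1) The hypothesis persists by Lemma~\ref{lem:transfer}, so every cyclic subgroup satisfies \eqref{eq:star}. The $u_\gamma$ then form a torsion group acting faithfully on the lattice $\End(A_2)$, and such a group is finite. On a finite index subgroup we obtain the homomorphism \eqref{eq:hom}, as in \S\ref{ss:main}. Its values are torsion, and the same argument gives \eqref{eq:star} for $\Gamma$.

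(2) The elements of $F$ have finite orbits under the original group $\tG$. They are therefore algebraic over the original field of invariants, hence over $R$. All valuations of $F$ are trivial, so $A_2=0$ and \eqref{eq:star} holds.\qed

\subsection{Proof of Corollary~\ref{cor:fiberwise}}
Here $\tG=\langle f\rangle\times\Aut(\bar K/K)$. So in the normal form we may assume that $\Gamma$ is generated by an iterate of $f$, acting trivially on the base. We have an isogeny $P_{\bar K}/A^{\nd}\to(A_2)_{\bar K}$, and its linear part divides multiplication by some integer. By (S2), the condition of the corollary is therefore equivalent to the following: some iterate $\gamma$ of $f$ has $u_\gamma=1$ and $\tau_v(s_\gamma)=0$ for all $v$. This follows from \eqref{eq:star}, and it implies (2) by Lemma~\ref{lem:explicit}.

If the condition holds and $A^{\nd}\neq A_{\bar K}$, then the eigenvalues of $f$ on the non-zero subspace $H^1(P_{\bar K}/A^{\nd})$ of $H^1(P_{\bar K})$ are roots of unity. This gives the second assertion.\qed

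\subsection{Proof of Corollary~\ref{cor:elliptic}}
If $j\in k$, all skeleta are points and Theorem~\ref{thm:main} applies. Let $j\notin k$. Then $A$ degenerates at the poles of $j$, so $A_1=0$ in the normal form. If $\Gamma$ is regularizable, \eqref{eq:star} gives the stated action with $E=A_2$.

Conversely, consider such an action. After enlarging $F$, the identity component $G$ of the N\'eron model of $E$ over the smooth projective curve $S$ with function field $F$ is semi-abelian. There are finitely many bad fibers, so $G(S)$ has finite index in $E(F)$. Thus (3) holds.

Finally, $A_{\bar K}$ and its isogenies to $E_{\bar K}$ are defined over $\bar F=\overline{k(j)}$. If such an isogeny takes a positive multiple of $s$ to a point of $E(F)$, then $s$ is an $\bar F$-point. Conversely, if the pair is defined over $\bar F$, the translation takes the stated form after a base change.\qed

\subsection{Proof of Corollary~\ref{cor:normal}}
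By Corollary~\ref{cor:fiberwise} and Poincar\'e reducibility, the translation is regularizable if and only if there is $m\ge1$ with $\tau_v(ms)=0$ for all $v$. This says that the closure of $ms$ in $G$ is proper over $S$. As $S$ is smooth, the extension theorem of \cite{GLL15} makes it equivalent to $ms\in G(S)$.

If $ms\in G(S)$, then near each point of $S$ it lifts to a holomorphic section of $\Lie(G/S)$. The local classes of $ms$ vanish, so $s$ has no singularity.

Conversely, suppose that $s$ has no singularity. By compactness, there are $m\geq1$ and a finite cover of $S$ by analytic open sets $W$ such that $ms$ lifts to $\Lie(G/S)$ over each $W\cap U$. So $ms$ is divisible by every $n\geq1$ among holomorphic sections of $G$ over $W\cap U$.

Let $c\colon\DD\to S$ be a germ of curve with $c(\DD^*)\subset U$. The $n$-th division points of $c^*(ms)$ obtained in this way are single-valued on $\DD^*$ and algebraic over $\CC\{t\}$, hence meromorphic. The image of $c^*(ms)$ in the finite component group of the N\'eron model is therefore divisible by every $n$, so it vanishes. Thus $c^*(ms)$ extends to a section of $c^*G$. By curve selection, the closure of $ms$ in $G$ is proper over $S$.\qed

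\subsection{Two examples}

\begin{example}\label{ex:cremona}
Let $R=\CC$ and $K=\CC(a,b)$. Let $A$ be the curve $y^2=x^3+ax^2+bx+1$, whose $j$-invariant is non-constant, and let $s=(0,1)$. The geometric isomorphism class of $(A,s)$ determines $(a,b)$ up to $(a,b)\mapsto(\zeta a,\zeta^2b)$ with $\zeta^3=1$. So the pair cannot be defined over a field of transcendence degree one. By Corollary~\ref{cor:elliptic}, the translation by $s$ is not regularizable. Since $K(A)=\CC(x,y,a)$, it is a Cremona transformation of $\PP^3$.
\end{example}

\begin{example}\label{ex:tate}
Let $R=\CC\{t_1,t_2\}$ and $K=k$. Let $A$ be the Tate curve with parameter $q=t_1t_2$, and $s$ the point with multiplicative parameter $t_1$. Tate's series for the coordinates of $s$ are convergent power series in $t_1$ and $q/t_1=t_2$, so $s\in A(K)$. Let $v$ be the monomial valuation with $v(t_1)=1$ and $v(t_2)=\sqrt2$. The translation by $s$ acts on $\Sigma_v(A)=\RR/(1+\sqrt2)\ZZ$ as the rotation by $1$, which has infinite order. So it is not regularizable over the germ of $\DD^2$ at the origin. Yet its restriction to any germ of disk not contained in $\{t_1t_2=0\}$ is a one-parameter family of translations, which is regularizable by \cite[Theorem~5]{FK}.
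\end{example}

\end{document}
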